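\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thr}{Theorem}[section]
\newtheorem{lem}[thr]{Lemma}
\newtheorem{cor}[thr]{Corollary}
\newtheorem{claim}[thr]{Claim}
\newtheorem{que}[thr]{Question}

\theoremstyle{remark}
\newtheorem{remr}[thr]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Forms of unequal degrees over a $C_1$ field]{Forms of unequal degrees over \\ a quasi-algebraically closed field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11E76, 11D72, 12F05, 14G05}
\keywords{Quasi-algebraically closed field, normic form, Tsen rank, complete intersection}

\begin{abstract}
A field is $C_1$ if every form whose degree is less than the number of variables has a non-trivial zero. We prove that, over any such field, forms of degrees $d_1,\ldots,d_r$ in more than $d_1+\ldots+d_r$ variables have a non-trivial common zero. Lang obtained this in 1952 for fields with normic forms of all degrees. We also remove his hypothesis for strongly $C_i$ fields, for every $i$.
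\end{abstract}

\maketitle

\section{Introduction}

Fields over which equations in many variables are always solvable have been studied since the work of Artin, Chevalley and Tsen~\cite{Tsen}. They play a role in Galois cohomology~\cite{Ax}, in Diophantine inequalities~\cite{SW}, and in the arithmetic of rationally connected varieties~\cite{CT, Wit}. Let $\mathbb{F}$ be a field and $i\geqslant1$ an integer. One says that $\mathbb{F}$ is $C_i$ if every form of degree $d\geqslant1$ in more than $d^i$ variables has a non-trivial zero over $\mathbb{F}$, and that $\mathbb{F}$ is \textit{strongly} $C_i$ if the same holds for all polynomials without constant term. The $C_1$ fields are also called \textit{quasi-algebraically closed}. These definitions involve a single equation. Lang's paper~\cite{Lang} of 1952 left open whether they also control systems of equations.

\begin{que}\cite[Section~1.1.4]{Wit}\label{QueLang}
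Let $f_1,\ldots,f_r$ be forms of degrees $d_1,\ldots,d_r$ in $n$ variables over a $C_i$ field. If $n>d_1^i+\ldots+d_r^i$, must they have a non-trivial common zero?
\end{que}

The answer is known to be positive in two general situations: when $d_1=\ldots=d_r$~\cite{Lang, Nag}, and when the field has a normic form of order $i$ in every degree~\cite[Theorem~4]{Lang}. Here, a form of degree $d$ is \textit{normic of order} $i$ if it has $d^i$ variables and no non-trivial zero. There are also results on particular fields; a recent one concerns the nonreal function fields over $\mathbb{R}$~\cite{Ber}. Lang's hypothesis is a real restriction. For instance, if all finite extensions of a field have degrees that are powers of a prime $p$, then it has no normic form of any degree $d>1$ prime to $p$.

The case $i=1$ belongs to the $C_1$ \textit{conjecture} of Koll\'ar, Lang and Manin, which predicts a rational point on every smooth proper separably rationally connected variety over a $C_1$ field. This conjecture holds over finite fields~\cite{Esn} and over function fields of curves over algebraically closed fields~\cite{GHS, dJS}. Over a general $C_1$ field, it has been verified for weighted complete intersections~\cite[IV.6.7]{Kol}, for hypersurfaces in many toric varieties~\cite{Guil}, and for Fano varieties of large index in characteristic zero~\cite{Pier}, but each of these three results assumes normic forms of every degree.

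Our main result is that \textit{Question~\ref{QueLang} has a positive answer over every $C_1$ field}. We prove this for weighted forms as well (Theorem~\ref{ThrMain}), and we deduce the $C_1$ conjecture for complete intersections. For every $i$, we obtain a positive answer over strongly $C_i$ fields, even for non-homogeneous polynomials (Theorem~\ref{ThrStrong}). For an arbitrary $C_i$ field with $i\geqslant2$, we do not settle Question~\ref{QueLang}. In this case we show that one normic form of prime power degree is enough, and that any counterexample must have a degree divisible by a certain prime depending only on the field (Theorems~\ref{ThrMain} and~\ref{ThrAny}).

In Section~2, we use a maximal field in the manner of Shitov~\cite{Shi} to find a substitute for one normic form of prime degree. In Section~3, we derive the results from a claim on multiplicative functions. Section~4 is devoted to the proof of that claim.

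\section{The field}

We begin with some notation. A system of polynomials in $N$ variables over $\mathbb{F}$ is \textit{anisotropic} if the origin is its only common zero in $\mathbb{F}^N$. The zero polynomial is regarded as a form of every degree. For a positive integer $m$, we denote by $a(m)$ the supremum of the ratios $N/R$ over all anisotropic systems of $R$ forms of degree $m$ in $N$ variables over $\mathbb{F}$. The form $x^m$ shows that $a(m)\geqslant1$. The following is the Lang--Nagata theorem.

\begin{thr}\cite[Theorems~1a and~1b]{Nag}\label{ThrLN}
Let $N>Rm^i$. Over a $C_i$ field, any $R$ forms of degree $m$ in $N$ variables have a non-trivial common zero. Over a strongly $C_i$ field, the same is true of any $R$ polynomials of degree at most $m$ without constant terms.
\end{thr}

So we have $a(m)\leqslant m^i$ if $\mathbb{F}$ is $C_i$, and a normic form of order $i$ and degree $m$ forces equality. Unlike the existence of a normic form, a lower bound for $a(m)$ can be obtained in an algebraic extension of $\mathbb{F}$.

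\begin{lem}\label{LemDescent}
If an algebraic extension of $\mathbb{F}$ has an anisotropic form of degree $m$ in $N$ variables, then $a(m)\geqslant N$.
\end{lem}

\begin{proof}
The coefficients of this form generate an extension $E\supset\mathbb{F}$ of finite degree $e$, and the form is anisotropic over $E$. In a basis of $E$ over $\mathbb{F}$, the corresponding map $E^N\to E$ is an anisotropic system of $e$ forms of degree $m$ in $eN$ variables.
\end{proof}

For the rest of this section, assume that $\mathbb{F}$ differs from its algebraic closure $\mathcal{H}$, and fix $\xi\in\mathcal{H}\setminus\mathbb{F}$. Consider the fields between $\mathbb{F}$ and $\mathcal{H}$ that do not contain $\xi$. This family is closed under unions of chains, so it has a maximal member $\mathcal{F}$ by Zorn's lemma. Every subfield of $\mathcal{H}$ strictly containing $\mathcal{F}$ contains $\xi$.

\begin{lem}\label{LemPrime}
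The degree of $\mathcal{F}(\xi)$ over $\mathcal{F}$ is prime.
\end{lem}

\begin{proof}
If $\xi$ is inseparable over $\mathcal{F}$ and $p$ is the characteristic, then $\mathcal{F}(\xi)$ has degree $p$ over $\mathcal{F}(\xi^p)$. The latter field does not contain $\xi$, so it equals $\mathcal{F}$.

If $\xi$ is separable, let $G$ be the Galois group of the normal closure of $\mathcal{F}(\xi)$ over $\mathcal{F}$, and let $H\neq G$ be the stabilizer of $\xi$. The fixed field of any proper subgroup of $G$ contains $\xi$, so every proper subgroup lies in $H$. Hence any element outside $H$ generates $G$. Thus $H$ is a maximal subgroup of a cyclic group, and its index is prime.
\end{proof}

\begin{cor}\label{CorPrime}
If $\mathbb{F}$ is not algebraically closed, then $a(p)\geqslant p$ for some prime $p$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{LemDescent} to the norm form of $\mathcal{F}(\xi)$ over $\mathcal{F}$.
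\end{proof}

\section{The forms}

From now on, $\mathbb{F}$ is a $C_i$ field. We record weights and degrees by finite multisets of positive integers. We write $[m]$ for the multiset with the single element $m$, and $W+V$ for the union in which multiplicities are added. Further, $NW$ is the sum of $N$ copies of $W$, and $WV$ is the multiset of all products $wv$ with $w\in W$, $v\in V$. Sums over multisets take multiplicities into account.

For $W=[w_1]+\ldots+[w_n]$ and $V=[v_1]+\ldots+[v_r]$, we write $W\preceq V$ if there is an anisotropic system $f_1,\ldots,f_r\in\mathbb{F}[x_1,\ldots,x_n]$ in which $f_j$ is homogeneous of degree $v_j$ when each $x_k$ is given the weight $w_k$. Thus $a(m)$ is the supremum of $N/R$ subject to $N[1]\preceq R[m]$.

Substituting one system into another shows that $\preceq$ is transitive. Writing two systems in disjoint sets of variables shows that relations can be added. Multiplying all weights by $u$ turns $W\preceq V$ into $[u]W\preceq[u]V$. It follows that $W\preceq V$ implies $UW\preceq UV$ for every $U$, and hence
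\begin{equation}\label{eqPower}
W\preceq V\quad\Longrightarrow\quad [u]W^k\preceq[u]V^k\quad\text{for all integers } u,k\geqslant1.
\end{equation}

\begin{lem}\label{LemCount}
If $W\preceq V$ and $D$ is a common multiple of the elements of $V$, then
$$\sum_{w\in W}a(w)\leqslant a(D)\sum_{v\in V}\frac{1}{a(D/v)}.$$
\end{lem}

\begin{proof}
Choose relations $N_w[1]\preceq R_w[w]$ for $w\in W$, and $N'_v[1]\preceq R'_v[D/v]$ for $v\in V$. The latter give $N'_v[v]\preceq R'_v[D]$. If $T$ is a common multiple of all $R_w$ and $N'_v$, then
$$\Bigl(T\sum_{w\in W}\frac{N_w}{R_w}\Bigr)[1]\;\preceq\; TW\;\preceq\; TV\;\preceq\;\Bigl(T\sum_{v\in V}\frac{R'_v}{N'_v}\Bigr)[D].$$
Therefore $\sum N_w/R_w\leqslant a(D)\sum R'_v/N'_v$. It remains to let $N_w/R_w$ approach $a(w)$ and $N'_v/R'_v$ approach $a(D/v)$.
\end{proof}

Taking $W=V=[m]$ and $D=mm'$, we get
\begin{equation}\label{eqMult}
a(mm')\geqslant a(m)a(m')\geqslant a(m).
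\end{equation}

Let $S$ be a finite set of primes. An \textit{$S$-number} is a positive integer all of whose prime factors lie in $S$. Given real numbers $\theta_\ell\geqslant0$ for $\ell\in S$, define a completely multiplicative function $\nu$ on $S$-numbers by $\nu(\ell)=\ell^{\theta_\ell}$, and put $\nu(W)=\sum_{w\in W}\nu(w)$. Note that $\nu(W^k)=\nu(W)^k$. We call $\nu$ a \textit{measure} with \textit{exponents} $\theta_\ell$ if $\nu(W)\leqslant\nu(V)$ for all multisets of $S$-numbers satisfying $W\preceq V$.

\begin{lem}\label{LemRaise}
Assume that there is a measure whose exponents do not exceed a real number $J$. If $W\preceq V$ are multisets of $S$-numbers, then $\sum_{w\in W}w^J\leqslant\sum_{v\in V}v^J$.
\end{lem}

\begin{proof}
Let $\nu$ be this measure. For an $S$-number $h$, let $W_h$ and $V_h$ consist of those elements of $W$ and $V$ that are divisible by $h$. In a system witnessing $W\preceq V$, set to zero all variables whose weights are not divisible by $h$. The polynomials whose degrees are not divisible by $h$ then vanish identically. So either $W_h$ is empty or $W_h\preceq V_h$, and in both cases $\nu(W_h)\leqslant\nu(V_h)$.

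The function $\mu(m)=m^J/\nu(m)$ is completely multiplicative and is at least one. Let $c$ be the multiplicative function with $c(\ell^t)=\mu(\ell)^t-\mu(\ell)^{t-1}$ for $t\geqslant1$. Then $c\geqslant0$ and $\mu(m)=\sum_{h\mid m}c(h)$, so
$$\sum_{w\in W}w^J=\sum_h c(h)\nu(W_h)\leqslant\sum_h c(h)\nu(V_h)=\sum_{v\in V}v^J.\qedhere$$
\end{proof}

\begin{claim}\label{ClaMeasure}
Let $\mathbb{F}$ be a $C_i$ field, let $m>1$ be an integer, and let $S$ be the set of prime factors of $m$. Then there is a measure $\nu$ on $S$-numbers such that

\noindent (1) $\nu(m)\leqslant m^i$;

\noindent (2) at most one of the exponents $\theta_\ell$, $\ell\in S$, is larger than the smallest of them.
\end{claim}

We postpone the proof of Claim~\ref{ClaMeasure} to Section~4 and turn to its consequences.

\begin{thr}\label{ThrMain}
Let $\mathbb{F}$ be a $C_i$ field. Assume either that $i=1$, or that some algebraic extension of $\mathbb{F}$ has a normic form of order $i$ whose degree is a prime power greater than one. Give the variables $x_1,\ldots,x_n$ positive integer weights $w_1,\ldots,w_n$, and let $f_1,\ldots,f_r\in\mathbb{F}[x_1,\ldots,x_n]$ be weighted homogeneous of positive degrees $d_1,\ldots,d_r$. If
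$$w_1^i+\ldots+w_n^i>d_1^i+\ldots+d_r^i,$$
then $f_1,\ldots,f_r$ have a non-trivial common zero in $\mathbb{F}^n$.
\end{thr}

\begin{proof}
We have to show that $W\preceq V$ implies $\sum_{w\in W}w^i\leqslant\sum_{v\in V}v^i$. If $\mathbb{F}$ is algebraically closed, then an anisotropic system has at least as many equations as variables, by the dimension theorem. So the constant function $1$ is a measure for every $S$, and Lemma~\ref{LemRaise} applies.

Otherwise, Corollary~\ref{CorPrime} or Lemma~\ref{LemDescent} gives a prime $p$ and an integer $t\geqslant1$ with $a(p^t)\geqslant p^{ti}$. Let $L$ be the product of all elements of $W$ and $V$. Take an integer $K\geqslant1$, and let $\nu$ be the measure that Claim~\ref{ClaMeasure} provides for $m=p^KL$. Any relation $N[1]\preceq R[p^t]$ implies $N\leqslant R\nu(p^t)$, so $\nu(p^t)\geqslant a(p^t)$, that is, $\theta_p\geqslant i$.

If $\theta_p$ is the smallest exponent, then all exponents are at least $i$, and they all equal $i$ by the item~(1) of the claim. If $\theta_p$ is not the smallest exponent, then it is the largest one by the item~(2). In both cases, no exponent exceeds $\theta_p$. Since $p^{K\theta_p}\leqslant\nu(m)\leqslant p^{Ki}L^i$, no exponent exceeds
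$$J=i+\frac{i\log L}{K\log p}.$$
Lemma~\ref{LemRaise} gives $\sum w^J\leqslant\sum v^J$, and we let $K$ tend to infinity.
\end{proof}

\begin{cor}\label{CorFano}
Over a $C_1$ field, every smooth separably rationally connected complete intersection in a projective space has a rational point.
\end{cor}

\begin{proof}
Let $X\subset\mathbb{P}^{n-1}$ be a complete intersection of degrees $d_1,\ldots,d_r$ as in the statement; we may assume $\dim X>0$. Its canonical bundle $\mathcal{O}_X(\sum d_j-n)$ has no non-zero sections~\cite[IV.1.11]{Kol}, so $\sum d_j<n$. Apply Theorem~\ref{ThrMain} with all weights equal to one.
\end{proof}

The next result needs no assumption on normic forms.

\begin{thr}\label{ThrAny}
For every $C_i$ field, there are an integer $J$ and a prime $q$ such that forms of degrees $d_1,\ldots,d_r$ in $n$ variables have a non-trivial common zero in each of the following cases:

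\noindent (1) $n>d_1^J+\ldots+d_r^J$;

\noindent (2) $n>d_1^i+\ldots+d_r^i$, and $q$ divides none of $d_1,\ldots,d_r$.
\end{thr}

\begin{proof}
Call a relation $n[1]\preceq V$ \textit{bad} if $n>\sum_{v\in V}v^i$. We may assume that there is a bad relation $n_0[1]\preceq V_0$. Let $S_0$ be the set of primes dividing some element of $V_0$. This set is non-empty, since a system of linear forms cannot give a bad relation. We put $s=|S_0|$ and $J=is$.

Let $L$ be any positive integer divisible by all primes in $S_0$. For $K\geqslant1$, take the measure $\nu$ that Claim~\ref{ClaMeasure} provides for
$$m=L\prod_{\ell\in S_0}\ell^{\lfloor K/\log\ell\rfloor}.$$
Since $n_0\leqslant\nu(V_0)$, we have $\theta_q>i$ for some $q\in S_0$. The smallest exponent is at most $i$ because $\nu(m)\leqslant m^i$, so all exponents other than $\theta_q$ are at most $i$. Moreover,
$$\theta_q(K-\log q)\leqslant\log\nu(m)\leqslant i(Ks+\log L).$$
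Thus, for fixed $L$, all exponents are at most $J+o(1)$ as $K\to\infty$.

Given any relation $n[1]\preceq V$, choose $L$ divisible by the elements of $V$. Then $n\leqslant\nu(V)\leqslant\sum v^{J+o(1)}$, which proves~(1). If~(2) failed for every $q\in S_0$, we would have bad relations $n_q[1]\preceq V_q$ with the elements of $V_q$ prime to $q$. Choose $L$ divisible by the elements of all $V_q$. For the prime $q$ found above, we get $n_q\leqslant\nu(V_q)\leqslant\sum_{v\in V_q}v^i$, a contradiction.
\end{proof}

For strongly $C_i$ fields, Lemma~\ref{LemCount} suffices and Claim~\ref{ClaMeasure} is not needed. The conclusion below is Tsen's condition $T_i$~\cite{Tsen}, so the Tsen rank of a field that is not algebraically closed equals the least $i$ for which it is strongly $C_i$.

\begin{thr}\label{ThrStrong}
Over a strongly $C_i$ field, polynomials without constant terms of degrees $d_1,\ldots,d_r$ in $n>d_1^i+\ldots+d_r^i$ variables have a non-trivial common zero.
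\end{thr}

\begin{proof}
Modify the definition of $W\preceq V$ by allowing $f_j$ to be any polynomial without constant term of weighted degree at most $v_j$, and let $b(m)$ be the corresponding analogue of $a(m)$. The proofs of~\eqref{eqPower}, Lemma~\ref{LemCount} and~\eqref{eqMult} apply unchanged. In addition, $b$ is non-decreasing, and $1\leqslant b(m)\leqslant m^i$ by Theorem~\ref{ThrLN}.

Let $\theta\leqslant i$ be the supremum of $\log b(g)/\log g$ over the integers $g>1$. Fix $\eta>0$ and choose $g$ such that $b(g)=g^{\tau}$ with $\tau\geqslant\theta-\eta$. For every $m$, we have
$$m^\theta\geqslant b(m)\geqslant b(g)^{\lfloor\log_g m\rfloor}\geqslant m^\tau/b(g).$$
Suppose that $n[1]\preceq V=[d_1]+\ldots+[d_r]$, and put $L=d_1\cdots d_r$. Lemma~\ref{LemCount}, applied to $n^k[1]\preceq V^k$ and $D=L^k$, gives
$$n^k\leqslant D^\theta\sum_{v\in V^k}b(g)\,(v/D)^\tau\leqslant b(g)\,L^{k\eta}\,(d_1^i+\ldots+d_r^i)^k.$$
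Taking $k$th roots and letting $k\to\infty$ and then $\eta\to0$, we get $n\leqslant d_1^i+\ldots+d_r^i$.
\end{proof}

\begin{remr}
A remark in~\cite[Section~2]{SW} states that $C_i$ fields are strongly $C_{i+1}$, which would allow $J=i+1$ in Theorem~\ref{ThrAny}. That remark appears to require Theorem~\ref{ThrLN} for forms of unequal degrees, and we do not rely on it.
\end{remr}

\section{Proof of Claim~\ref{ClaMeasure}}

The measure will be the derivative of the growth rate of $a$ at a generic point. The item~(2) of the claim comes from the fact that degrees can be added as well as multiplied, so we deal with this first.

\begin{lem}\label{LemSum}
For positive integers $m_1,\ldots,m_T$, we have
$$a(m_1+\ldots+m_T)\geqslant\frac1T\min_t a(m_t).$$
\end{lem}

\begin{proof}
Let $0<\rho<\min_t a(m_t)$. For every $t$, choose an anisotropic system of forms $f_{t,1},\ldots,f_{t,R_t}$ of degree $m_t$ in $N_t>\rho R_t$ variables. Replacing each system by several disjoint copies of it, we may assume that they all involve the same variables $x=(x_1,\ldots,x_N)$. With a new indeterminate $z$, consider
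$$P(x,z)=\prod_{t=1}^T\bigl(f_{t,1}(x)+f_{t,2}(x)z+\ldots+f_{t,R_t}(x)z^{R_t-1}\bigr).$$
As a polynomial in $z$, it has at most $R_1+\ldots+R_T<TN/\rho$ coefficients, and these are forms of degree $m_1+\ldots+m_T$ in $x$. At a non-zero point of $\mathbb{F}^N$, every factor is a non-zero element of $\mathbb{F}[z]$, and so is the product. Hence the coefficients form an anisotropic system, and $a(m_1+\ldots+m_T)>\rho/T$.
\end{proof}

\begin{lem}\label{LemCoins}
Let $g,h>1$ be coprime integers and $K\geqslant1$. For $t=0,\ldots,K$, let $u_t=g^th^{y_t}$, where $y_t\geqslant0$ is the least integer for which $u_t\geqslant g^K$. Then $u_t<hg^K$, and for all positive integers $u$ and $M\geqslant Khg^{K+1}$ we have
$$a(uM)\geqslant\frac{1}{K+1}\min_t a(uu_t).$$
\end{lem}

\begin{proof}
We have $u_K=g^K$. For $t<K$ we have $y_t\geqslant1$, and $u_t<hg^K$ by minimality. Since $h$ is invertible modulo $g$, we can successively choose $c_0,\ldots,c_{K-1}\in\{0,\ldots,g-1\}$ so that $M-c_0u_0-\ldots-c_tu_t$ is divisible by $g^{t+1}$ for every $t<K$. The total amount subtracted is less than $Khg^{K+1}\leqslant M$, so what remains equals $c_Ku_K$ with an integer $c_K>0$. Thus $uM=\sum c_tuu_t$. Apply Lemma~\ref{LemSum} to the non-zero summands, for which $a(c_tuu_t)\geqslant a(uu_t)$ by~\eqref{eqMult}.
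\end{proof}

Let $S$ be as in Claim~\ref{ClaMeasure}. Denote by $\Omega$ the set of vectors in $\mathbb{R}^S$ with positive coordinates, and by $\|\cdot\|$ the maximum norm. For $x\in\Omega$, put
$$\langle x\rangle=\prod_{\ell\in S}\ell^{\lfloor x_\ell\rfloor},\qquad A(x)=\log a(\langle x\rangle).$$
By~\eqref{eqMult}, the function $A$ is non-decreasing in each coordinate. It is also superadditive, because $\langle x\rangle\langle y\rangle$ divides $\langle x+y\rangle$. Theorem~\ref{ThrLN} gives $0\leqslant A(x)\leqslant i\sum x_\ell\log\ell$.

\begin{lem}\label{LemLimit}
As the real number $T$ tends to infinity, $A(Tx)/T$ converges to a function $\varphi(x)$, uniformly on compact subsets of $\Omega$. This function is concave, positively homogeneous of degree one, and non-decreasing in each coordinate. It satisfies $0\leqslant\varphi(x)\leqslant i\sum x_\ell\log\ell$ and is differentiable on a dense subset of $\Omega$.
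\end{lem}

\begin{proof}
For $T\geqslant T_0>0$, we have $A(Tx)\geqslant\lfloor T/T_0\rfloor A(T_0x)$. So the limit exists and equals the supremum of $A(T_0x)/T_0$. It is homogeneous by construction, and it inherits the bounds, monotonicity and superadditivity from $A$. Hence it is concave. A finite concave function on an open convex set is continuous, and it is differentiable on a dense subset~\cite[Theorems~10.1 and~25.5]{Rock}.

Given a compact set and $\delta>0$, cover the set by finitely many boxes $\{x:x^-\leqslant x\leqslant x^+\}\subset\Omega$ with $\varphi(x^+)-\varphi(x^-)<\delta$. On such a box, $A(Tx)$ lies between $A(Tx^-)$ and $A(Tx^+)$. Convergence at the finitely many corners therefore gives $|A(Tx)/T-\varphi(x)|<2\delta$ on the whole set for large $T$.
\end{proof}

In the next three lemmas, $x\in\Omega$ is a fixed point at which $\varphi$ is differentiable, and $\lambda$ is the gradient of $\varphi$ at $x$. By monotonicity and Euler's identity,
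\begin{equation}\label{eqEuler}
\lambda_\ell\geqslant0\ \text{ for all }\ell\in S,\qquad \sum_{\ell\in S}\lambda_\ell x_\ell=\varphi(x)\leqslant i\sum_{\ell\in S} x_\ell\log\ell.
\end{equation}
We put $\theta_\ell=\lambda_\ell/\log\ell$, and we define $\nu(t)=\exp(\lambda\cdot y)$ for $t=\prod\ell^{y_\ell}$ with $y\in\mathbb{Z}^S$. In particular, $\nu(\ell)=\ell^{\theta_\ell}$.

\begin{lem}\label{LemLocal}
Let $C\geqslant1$ and $\eta>0$. For every sufficiently large integer $k$, there is an $S$-number $u$ with the following properties:

\noindent (1) $a(u^2)\leqslant\exp(\eta k)\,a(u)^2$;

\noindent (2) if $t=\prod\ell^{y_\ell}$ with $y\in\mathbb{Z}^S$ and $\|y\|\leqslant Ck$, then $ut$ is an integer and
$$\exp(-\eta k)\leqslant\frac{a(ut)}{a(u)\nu(t)}\leqslant\exp(\eta k).$$
\end{lem}

\begin{proof}
By differentiability, there is an $\varepsilon>0$ such that $\|z\|\leqslant C\varepsilon$ implies
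$$x+z\in\Omega\quad\text{and}\quad|\varphi(x+z)-\varphi(x)-\lambda\cdot z|\leqslant\eta\varepsilon/2.$$
We put $T=k/\varepsilon$ and $u=\langle Tx\rangle$. For $y$ as in~(2), we have $\|y/T\|\leqslant C\varepsilon$, and $ut=\langle T(x+y/T)\rangle$ is an integer. Lemma~\ref{LemLimit} gives $\log a(ut)=T\varphi(x+y/T)+o(k)$ uniformly in $y$; in particular, $\log a(u)=T\varphi(x)+o(k)$. Therefore
$$|\log a(ut)-\log a(u)-\lambda\cdot y|\leqslant\eta k/2+o(k),$$
which proves~(2). Since $u^2$ divides $\langle2Tx\rangle$, we also have $\log a(u^2)\leqslant A(2Tx)=2\log a(u)+o(k)$, which proves~(1).
\end{proof}

\begin{lem}\label{LemIsMeasure}
The function $\nu$ is a measure.
\end{lem}

\begin{proof}
Let $W\preceq V$ be multisets of $S$-numbers, and let $C\geqslant1$ bound the multiplicity of every prime in every element of $W$ and $V$. Fix $\eta>0$, and take $k$ and $u$ as in Lemma~\ref{LemLocal}. Every $v\in V^k$ divides $u$, so we can apply Lemma~\ref{LemCount} to the relation $[u]W^k\preceq[u]V^k$ with $D=u^2$. We get
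$$\sum_{w\in W^k}a(uw)\leqslant a(u^2)\sum_{v\in V^k}\frac{1}{a(u/v)}.$$
By Lemma~\ref{LemLocal}, the left-hand side is at least $\exp(-\eta k)\,a(u)\,\nu(W)^k$, and the right-hand side is at most $\exp(2\eta k)\,a(u)\,\nu(V)^k$. So $\nu(W)\leqslant\exp(3\eta)\,\nu(V)$ for every $\eta>0$.
\end{proof}

\begin{lem}\label{LemExponents}
If $g,h,\ell\in S$ and $g\neq h$, then $\theta_\ell\geqslant\min\{\theta_g,\theta_h\}$.
\end{lem}

\begin{proof}
Put $\theta=\min\{\theta_g,\theta_h\}$ and $C=\log_2\ell$, and fix $\eta>0$. For large $k$, take $u$ as in Lemma~\ref{LemLocal}, and let $K$ be the largest integer with $Khg^{K+1}\leqslant\ell^k$. Then $K=O(k)$, and the maximality of $K$ gives $K\log g=k\log\ell-O(\log k)$.

The numbers $u_t$ of Lemma~\ref{LemCoins} are less than $\ell^k$, so no prime occurs in them with multiplicity above $Ck$. Since they are products of powers of $g$ and $h$, we have $\nu(u_t)\geqslant u_t^\theta\geqslant g^{K\theta}$. Lemma~\ref{LemLocal} and Lemma~\ref{LemCoins} with $M=\ell^k$ now give
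$$\exp(\eta k)\,a(u)\,\ell^{k\theta_\ell}\geqslant a(u\ell^k)\geqslant\frac{\min_t a(uu_t)}{K+1}\geqslant\frac{\exp(-\eta k)\,a(u)\,g^{K\theta}}{K+1}.$$
We cancel $a(u)$, take logarithms, divide by $k$, and let $k\to\infty$. The result is $\theta_\ell\log\ell+2\eta\geqslant\theta\log\ell$, where $\eta>0$ is arbitrary.
\end{proof}

It remains to move the point $x$ to the required position.

\begin{proof}[Proof of Claim~\ref{ClaMeasure}]
Write $m=\prod_{\ell\in S}\ell^{z_\ell}$, so that $z\in\Omega$. By Lemma~\ref{LemLimit}, there is a sequence of points converging to $z$ at which $\varphi$ is differentiable. Since the coordinates of $z$ are positive, \eqref{eqEuler} shows that the gradients at these points are bounded. Passing to a subsequence, we may assume that they converge to a vector $\lambda$, and we define $\theta_\ell$ and $\nu$ from $\lambda$ as above.

The conclusions of Lemmas~\ref{LemIsMeasure} and~\ref{LemExponents} are families of non-strict inequalities between continuous functions of the gradient, so they hold in the limit. In particular, $\nu$ is a measure. If two exponents $\theta_g,\theta_h$ were larger than the smallest exponent $\theta_\ell$, this would contradict the inequality $\theta_\ell\geqslant\min\{\theta_g,\theta_h\}$; so the item~(2) holds. Finally, \eqref{eqEuler} gives $\log\nu(m)=\lambda\cdot z\leqslant i\log m$ in the limit, which is the item~(1).
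\end{proof}

This establishes all results of Section~3. In particular, Theorem~\ref{ThrMain} with $i=1$ and unit weights answers Question~\ref{QueLang} for every quasi-algebraically closed field.

\bigskip

The field of Section~2 resembles the one in Shitov's paper on commuting graphs~\cite{Shi}. There, Zorn's lemma produces a field whose non-trivial separable extensions all contain a fixed extension of prime degree. Maximal fields omitting an element were studied earlier by Quigley~\cite{Quig}. The substitutions in Lemma~\ref{LemCount} are those of Artin, Lang and Nagata~\cite{Lang, Nag}, and Lemma~\ref{LemSum} is a version for systems of the multiplication of norm forms used by Ax~\cite{Ax}. The search for monotone multiplicative functionals is modelled on Strassen's asymptotic spectrum~\cite{Str}, although no result of that theory is used.

\end{document}
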